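\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[OT2,T1]{fontenc}
\DeclareSymbolFont{cyr}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyr}{"58}
\newcommand{\Shb}{\overline{\Sha}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\m}{\mathfrak{m}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\diag}{diag}
\newtheorem{introtheorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Tate--Shafarevich groups of modular Jacobians]{Almost all modular Jacobians have non-trivial Tate--Shafarevich group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
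We prove that the Tate--Shafarevich group of $J_0(N)$ over $\Q$ is non-trivial for a set of levels $N$ of density one. We also prove that every finite abelian group of order prime to $6$ embeds in $\Sha(J_0(N))$ for infinitely many squarefree $N$. Both results come from an exact computation. Starting from a suitable newform with trivial $p$-Selmer group, we raise the level at three primes. At the resulting maximal ideal of the Hecke algebra, the Tate--Shafarevich group modulo its divisible subgroup is $(\Z/p^k\Z)^2$, where $k$ is the least depth of the three level-raising congruences.
\end{abstract}

\maketitle

\section{Introduction}

Let $J_0(N)$ denote the Jacobian of $X_0(N)$ over $\Q$. Its Tate--Shafarevich group
\[\Sha(J_0(N))=\ker\Big(H^1(\Q,J_0(N))\to\prod_{v}H^1(\Q_v,J_0(N))\Big)\]
measures the failure of the Hasse principle for torsors under $J_0(N)$. When $N$ is prime, Mazur showed that this group vanishes at every odd Eisenstein prime \cite[\S III.3]{Mazur}. The computations of Cremona--Mazur and Agashe--Stein \cite{CM,AS} exhibit many simple factors of $J_0(N)$ with non-trivial Tate--Shafarevich group. However, the classes that they construct are \emph{visible}, which means that they become trivial in $\Sha(J_0(N))$.

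Very little seems to be known about $\Sha(J_0(N))$ itself as $N$ varies. To our knowledge, it has been open whether this group is non-trivial for a positive proportion of $N$, and whether infinitely many primes occur as orders of elements in these groups. We answer both questions.

For an abelian variety $A/\Q$, let $\Shb(A)$ be the quotient of $\Sha(A)$ by its maximal divisible subgroup. It is isomorphic to a direct summand of $\Sha(A)$, and conjecturally the two are equal.

\begin{introtheorem}\label{thm:density}
We have $\Sha(J_0(N))\neq0$ for all $N$ outside a set of natural density zero. More precisely, fix $\theta<1$. For all $N$ outside a set of density zero, there is a prime $p>(\log\log N)^\theta$ such that $\Shb(J_0(N))$ contains $(\Z/p\Z)^2$.
\end{introtheorem}

\begin{introtheorem}\label{thm:groups}
Let $G$ be a finite abelian group of order prime to $6$. Then $G$ embeds in $\Shb(J_0(N))$ for infinitely many squarefree $N$.
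\end{introtheorem}

We deduce both theorems from the following result. Its terms are defined in Section~\ref{sec:selmer}. Roughly, a pair $(f,p)$ is \emph{good} if $f$ has trivial Selmer group at $p$ and is otherwise generic there. \emph{Admissible} primes are level-raising primes for $f$, and being \emph{linked} to a given admissible prime is a Chebotarev condition.

\begin{introtheorem}\label{thm:three}
Let $(f,p)$ be a good pair of level $M$, and let $\ell_1,\ell_2,\ell_3$ be pairwise linked admissible primes. Put $N=M\ell_1\ell_2\ell_3$ and
\[k=\min_i v_p\big(\ell_i+1-a_{\ell_i}(f)\big)\ge1.\]
Let $\m$ be the maximal ideal of the Hecke algebra of level $N$ over $\Z_p$ that is attached to $f$ and contains each $U_{\ell_i}-1$. Then
\[\Shb(J_0(N))[p^\infty]_\m\simeq(\Z/p^k\Z)^2.\]
\end{introtheorem}

These classes are not accounted for by any individual newform. Indeed, every newform belonging to $\m$ has divisible Selmer group (Lemma~\ref{lem:minors}). The classes come from the way in which the factors of $J_0(N)$ are glued together.

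The proof of Theorem~\ref{thm:three} compares two counts. The newforms belonging to $\m$ fall into eight families, according to which of the $\ell_i$ divide their level. Their Selmer corank is one in the \emph{four} families with an odd number of the $\ell_i$, and zero in the others. On the other hand, the Greenberg--Wiles formula shows that the dual Selmer group of $J_0(N)$ at $\m$ has only \emph{three} generators over the Hecke algebra. In Section~\ref{sec:hecke}, we write the Hecke algebra as a quotient of an explicit four-dimensional ring, on which the four odd families meet only in codimension two. In Section~\ref{sec:three}, we show that the missing generator forces torsion in the dual Selmer group, and we compute this torsion. Theorems~\ref{thm:groups} and~\ref{thm:density} are proved in Sections~\ref{sec:groups} and~\ref{sec:density}. The method says nothing about prime levels, or about the primes $p=2,3$.

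Several of our tools are borrowed. The use of admissible primes to raise and lower Selmer ranks follows Bertolini--Darmon \cite{BD} and Zhang \cite{Zhang}. Selmer complexes are due to Nekov\'a\v r \cite{Nekovar}, and Fouquet \cite{Fouquet} has studied them over Hecke algebras. Mazur--Rubin \cite{MR} describe Selmer modules by skew-Hermitian matrices in Iwasawa theory.

Elements of arbitrary prime order are known to occur in the Tate--Shafarevich groups of other abelian varieties over $\Q$. Shnidman--Weiss \cite{SW} find them in quadratic twists of varieties isogenous to optimal quotients of $J_0(N)$, and Flynn--Shnidman \cite{FS} make the $p$-rank arbitrarily large in varieties isogenous to certain superelliptic Jacobians. In both cases one is free to choose the variety within its isogeny class, and we have no such freedom. For $J_0(N)$ itself, the examples we know of come from numerical instances of invisible classes \cite{CM,Agashe}. Such an example can be moved to higher levels by degeneracy maps, as in Lemma~\ref{lem:level}, but for a fixed prime $p$ that argument reaches only a set of levels of density zero.

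\section{Selmer groups and admissible primes}\label{sec:selmer}

All newforms have weight two and trivial character. Given $p$, we regard their coefficients as elements of $\overline\Z_p$. Suppose that $g$ is a newform with irreducible residual representation, and with coefficients in the ring of integers $O$ of a finite extension $K/\Q_p$. We write $\rho_g$ for its Galois representation on $O^2$, with cyclotomic determinant, and we put $W_g=\rho_g\otimes K/O$. The Bloch--Kato Selmer group $\Sel(W_g)$ consists of the classes in $H^1(\Q,W_g)$ that are trivial at each place $v\ne p$, and that lie in $H^1_f(\Q_p,\rho_g)\otimes K/O$ at $p$.

\subsection{Good pairs}

\begin{definition}\label{def:good}
Let $M$ be squarefree, let $p\ge5$ be a prime not dividing $M$, and let $f$ be a newform of level $M$ with coefficients $a_n\in\Z_p$. Write $V$ for its residual representation. The pair $(f,p)$ is \emph{good} if:
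\begin{enumerate}
\item the image of Galois on $V$ is $\GL_2(\F_p)$;
\item for each prime $q\mid M$, we have $q\not\equiv\pm1\pmod p$ and $V$ is ramified at $q$;
\item $a_p\not\equiv1\pmod p$;
\item no other newform of level $M$ over $\overline\Z_p$ has residual representation $V$;
\item $\Sel(W_f)=0$.
\end{enumerate}
A prime $\ell\nmid Mp$ is \emph{admissible} if $\ell\not\equiv\pm1$ and $a_\ell\equiv\ell+1\pmod p$.
\end{definition}

Fix a good pair. If $q\mid M$, then Frobenius acts on the line $V^{I_q}$ by $\pm q\neq1$, so $H^0(\Q_q,V)=0$. At $p$, either $V$ is irreducible, or its constituents are a ramified character and the unramified character sending Frobenius to $a_p$. So $H^0(\Q_p,V)=0$ as well. Local duality and the local Euler characteristic formula now give
\begin{equation}\label{eq:vanish}
H^*(\Q_q,V)=0\ \text{ for }q\mid M,\qquad H^*(\Q_p,V)=H^1(\Q_p,V)\simeq\F_p^2.
\end{equation}
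The image of $H^1_f(\Q_p,\rho_f)$ in $H^1(\Q_p,V)$ is a line $L_p$, which is its own orthogonal complement for the local Tate pairing.

If $\ell$ is admissible, then $V\simeq\mu_p\oplus\F_p$ over $\Q_\ell$, and
\[H^1(\Q_\ell,V)=H^1(\Q_\ell,\mu_p)\oplus H^1(\Q_\ell,\F_p).\]
Each summand is a line. We call the first \emph{toric}; the second consists of the unramified classes. The Tate pairing on this plane is symmetric and non-degenerate, and the two summands are its only isotropic lines.

\subsection{Linked primes}

For a finite set $\Sigma$ of admissible primes, let $\Sel^\Sigma(V)\subset H^1(\Q,V)$ consist of the classes that lie in $L_p$ at $p$ and are unramified outside $\Sigma\cup\{p\}$.

\begin{lemma}\label{lem:GW}
We have $\dim\Sel^\Sigma(V)=\#\Sigma$. If $c_\ell$ generates $\Sel^{\{\ell\}}(V)$, then $c_\ell$ restricts to a non-zero toric class at $\ell$, and the $c_\ell$ with $\ell\in\Sigma$ form a basis of $\Sel^\Sigma(V)$.
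\end{lemma}

\begin{proof}
The group $\Sel^\emptyset(V)$ injects into $\Sel(W_f)$, so it vanishes. It contains the dual Selmer group of $\Sel^\Sigma(V)$. In the Greenberg--Wiles formula \cite[Thm.\ 8.7.9]{NSW}, the place $p$ contributes $1$, the infinite place contributes $-1$, and each $\ell\in\Sigma$ contributes $1$. This gives the dimension. The class $c_\ell$ is ramified at $\ell$, since $\Sel^\emptyset(V)=0$. Global reciprocity gives $\langle c_\ell,c_\ell\rangle_\ell=0$, so it is toric there. The $c_\ell$ are independent because they ramify at different primes.
\end{proof}

\begin{definition}
Distinct admissible primes $\ell,\ell'$ are \emph{linked} if $c_\ell$ has non-zero restriction at $\ell'$.
\end{definition}

This relation is symmetric, since reciprocity gives
\begin{equation}\label{eq:recip}
\langle c_\ell,c_{\ell'}\rangle_\ell+\langle c_\ell,c_{\ell'}\rangle_{\ell'}=0.
\end{equation}

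\begin{lemma}\label{lem:image}
Let $\ell_1,\dots,\ell_j$ be distinct admissible primes, with $j\ge0$, and let $k\ge1$. The homomorphism
\[(c_{\ell_1},\dots,c_{\ell_j},\rho_f)\colon G_\Q\to V^j\rtimes\GL_2(\Z/p^k\Z)\]
is surjective, and the target has abelianization $(\Z/p^k\Z)^\times$. Suppose that a prime $\ell\nmid Mp\ell_1\cdots\ell_j$ has Frobenius $(v_1,\dots,v_j,\gamma)$, where $\gamma$ is conjugate to $\diag(a,1)$ with $a\not\equiv\pm1\pmod p$, and no $v_i$ lies in $(\gamma-1)V$. Then $\ell$ is admissible, $\ell$ is linked to each $\ell_i$, and $p^k\mid\ell+1-a_\ell$.
\end{lemma}

\begin{proof}
Since $p\ge5$ and $\det\rho_f$ is surjective, $\rho_f$ is surjective \cite[IV.3.4]{SerreAb}. The central element $-1$ shows that $H^1(\GL_2(\Z/p^k\Z),V)=0$. Hence the $c_{\ell_i}$ restrict to linearly independent equivariant homomorphisms on the kernel of $\rho_f\bmod p^k$. As $V$ is absolutely irreducible, they map this kernel onto $V^j$. The abelianization is as stated, because $V$ has no coinvariants and $\mathrm{SL}_2(\Z/p^k\Z)$ is perfect. The last assertion follows from $H^1_{\mathrm{ur}}(\Q_\ell,V)=V/(\gamma-1)V$.
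\end{proof}

\section{The Hecke algebra at level $M\ell_1\ell_2\ell_3$}\label{sec:hecke}

In this section and the next, we keep the hypotheses of Theorem~\ref{thm:three}. Put $\Sigma=\{\ell_1,\ell_2,\ell_3\}$ and $J=J_0(N)$. Let $\TT$ be the full Hecke algebra of level $\Gamma_0(N)$ over $\Z_p$. The ideal $\m$ is generated by $p$, the $U_{\ell_i}-1$, and the $T_n-a_n$ with $n$ prime to $\ell_1\ell_2\ell_3$. Write $T=\TT_\m$.

Let
\[R=\Z_p[[s_1,t_1,s_2,t_2,s_3,t_3]]/(s_1t_1,\,s_2t_2,\,s_3t_3).\]
For $c\subset\{1,2,3\}$, let $I_c\subset R$ be generated by the $s_i$ with $i\in c$ and the $t_i$ with $i\notin c$. Then $R_c=R/I_c$ is a power series ring over $\Z_p$ in three variables. We abbreviate $(s)=(s_1,s_2,s_3)$ and $(t)=(t_1,t_2,t_3)$.

\begin{proposition}\label{prop:hecke}
The ring $T$ is a reduced complete intersection, and the localization $\rho$ of the $p$-adic Tate module of $J$ at $\m$ is free of rank two over $T$. There is a surjection $R\to T$ with the following properties.
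\begin{enumerate}
\item Let $\varphi$ be a Frobenius lift at $\ell_i$, and let $\tau$ generate the pro-$p$ quotient of inertia. In a suitable basis $e_1,e_2$ of $\rho$, we have
\[\rho(\varphi)=\begin{pmatrix}\ell_i/u_i&0\\0&u_i\end{pmatrix},\qquad\rho(\tau)=\begin{pmatrix}1&t_i\\0&1\end{pmatrix},\qquad u_i=1+s_i.\]
At each point $T\to\overline\Q_p$, exactly one of $s_i,t_i$ vanishes.
\item The kernel is generated by three elements $h_i\equiv s_i-\sigma_i\pmod{(t)}$, where $\sigma_i\in\Z_p$ has the same valuation as $\ell_i+1-a_{\ell_i}$.
\item If $\mathfrak a$ is one of the ideals $I_c$, $s_iR$ or $t_iR$, then $h_1,h_2,h_3$ is a regular sequence on $R/\mathfrak a$, and $T/\mathfrak aT$ is $\Z_p$-flat.
\end{enumerate}
\end{proposition}

The proof uses the work of Wiles and Taylor--Wiles, in the form given in \cite{DDT}. Let $R^\Sigma$ be the universal ring for deformations of $V$ that have cyclotomic determinant, are flat at $p$, have unipotent inertia at the primes dividing $M$, and are unramified outside $Mp$ and $\Sigma$. Let $\mathcal N_\Sigma$ be the set of newforms of level prime to $p$ that give such deformations. Let $T^\Sigma\subset\prod_{g\in\mathcal N_\Sigma}\overline\Z_p$ be the $\Z_p$-algebra generated by the Hecke eigenvalues at primes not dividing $Np$. Write $\pi\colon T^\Sigma\to\Z_p$ for the map given by $f$, and put $\eta=\pi(\operatorname{Ann}\ker\pi)$. We need two facts.
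\begin{itemize}
\item The map $R^\Sigma\to T^\Sigma$ is an isomorphism of complete intersections, and the same holds with $\Sigma$ replaced by $\emptyset$ \cite[Thm.\ 3.42]{DDT}.
\item The ideal $\eta$ is divisible by $\prod_i(\ell_i-1)\big((\ell_i+1)^2-a_{\ell_i}^2\big)$ \cite[Thm.\ 3.36]{DDT}.
\end{itemize}

\begin{proof}[Proof of Proposition~\ref{prop:hecke}]
We first prove (1) for the universal deformation $\rho^\Sigma$ over $T^\Sigma$, whose maximal ideal we call $\mathfrak n$. Put $\ell=\ell_i$. The image of inertia is pro-$p$. By Hensel's lemma, we may write $\rho^\Sigma(\varphi)=\diag(\ell/u,u)$ with $u\equiv1\pmod{\mathfrak n}$. Write
\[\rho^\Sigma(\tau)=1+B,\qquad B=\begin{pmatrix}a&t\\b&d\end{pmatrix},\qquad I=(a,b,d).\]
The entries of $B^2$ lie in $\mathfrak nI$. The relation $\varphi\tau\varphi^{-1}=\tau^\ell$ therefore shows that $(\ell-1)a$, $(\ell-1)d$ and $(u^2/\ell-\ell)b$ lie in $\mathfrak nI$. The three coefficients are units, so $I=0$ by Nakayama's lemma. The remaining entry gives $(u-1)t=0$. We obtain a map $R\to T^\Sigma$.

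Let $g\in\mathcal N_\Sigma$. By local-global compatibility, if $t(g)\ne0$, then $\ell$ exactly divides the level of $g$ and $a_\ell(g)=u(g)=1$. If $t(g)=0$, then $\ell$ does not divide the level, and $u(g)$ is a root of $X^2-a_\ell(g)X+\ell$. In that case $u(g)\neq1$ by the Weil bound.

We now identify $T^\Sigma$ with $T$. By the previous paragraph, $\mathcal N_\Sigma$ is the set of newforms of level dividing $N$ with residual representation $V$. Their levels are divisible by $M$. In the space of level $N$ forms arising from $g\in\mathcal N_\Sigma$, there is exactly one eigenform with all $U_{\ell_i}\equiv1$, and its generalized eigenspace is a line. On this line, $U_{\ell_i}$ acts by $u_i(g)$. For $q\mid M$, the operator $U_q$ acts by the sign $a_q$, which is determined by $V$. Moreover, $\TT$ is generated by the operators of index prime to $p$ \cite[Lem.\ 4.1]{DDT}. It follows that $T$ is reduced, that its points are the forms in $\mathcal N_\Sigma$, and that $T=T^\Sigma$. Since $p\nmid2N$ and $V$ is absolutely irreducible, $\rho$ is free of rank two \cite[Thm.\ 4.18]{DDT}. It has the same traces as $\rho^\Sigma$, so the two are isomorphic. This proves (1).

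For (2), note that $T/(t)=R^\emptyset=T^\emptyset=\Z_p$, by Definition~\ref{def:good}(4). So $R\to T$ is surjective. Put $\sigma_i=\pi(s_i)$. The identity
\[\ell_i+1-a_{\ell_i}=\pi\big((1-u_i)(1-\ell_i/u_i)\big)\]
gives the valuation of $\sigma_i$. Choose $h_i\equiv s_i-\sigma_i\pmod{(t)}$ in the kernel of $R\to T$, and let $R'=R/(h_1,h_2,h_3)$. The kernel $\mathfrak p$ of $R'\to T\to\Z_p$ is generated by the $t_i$, and $\sigma_it_i=(\sigma_i-s_i)t_i\in\mathfrak p^2$. Thus
\[\operatorname{length}(\mathfrak p/\mathfrak p^2)\le\sum_iv_p(\sigma_i)\le\operatorname{length}(\Z_p/\eta)<\infty.\]
By the Wiles--Lenstra criterion \cite[Criterion I]{dSRS}, the map $R'\to T$ is an isomorphism.

Finally, each ring $R/\mathfrak a$ in (3) is Cohen--Macaulay of dimension four. As $T$ is finite over $\Z_p$, the elements $h_1,h_2,h_3,p$ form a system of parameters for it, and hence a regular sequence.
\end{proof}

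\section{The Selmer group of $J_0(M\ell_1\ell_2\ell_3)$}\label{sec:three}

Let $X$ be the Pontryagin dual of $\Sel_{p^\infty}(J)_\m$. Since $J(\Q)\otimes\Q_p/\Z_p$ is divisible, $\Shb(J)[p^\infty]_\m$ is dual to the $\Z_p$-torsion subgroup of $X$. We will find a presentation of $X$ over $T$, and then lift it to $R$.

\subsection{A presentation over the Hecke algebra}

Galois cohomology of $\rho$, either local or with restricted ramification, is computed by a perfect complex of $T$-modules whose formation commutes with change of coefficients \cite[Ch.\ 4]{Nekovar}. In particular, \eqref{eq:vanish} shows that $\rho$ has no cohomology at the primes dividing $M$. It also shows that the cohomology at $p$ is concentrated in degree one, where it is free of rank two.

\begin{lemma}\label{lem:atp}
The submodule $H^1_f(\Q_p,\rho)\subset H^1(\Q_p,\rho)$ is a direct summand, free of rank one over $T$.
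\end{lemma}

\begin{proof}
This submodule is the $\m$-part of the $p$-adic completion of $J(\Q_p)$, embedded by the Kummer map. By the Eichler--Shimura relation, $T_p-1-p$ kills $J(\F_p)$. This operator is a unit in $T$, by Definition~\ref{def:good}(3). So only the formal group contributes, and the logarithm identifies $H^1_f(\Q_p,\rho)$ with $\operatorname{Lie}(J/\Z_p)_\m$. By $q$-expansions, the latter is $\Hom(S_2(\Gamma_0(N),\Z_p),\Z_p)_\m\simeq T$. The cokernel $Q$ of the Kummer map is $\Z_p$-free. As $T$ is Gorenstein, $\operatorname{Ext}^1_T(Q,T)\simeq\operatorname{Ext}^1_{\Z_p}(Q,\Z_p)=0$, so the inclusion splits.
\end{proof}

Let $S$ consist of $\infty$ and the primes dividing $Np$. For a $T$-module $B$ that is $p$-power torsion, let $\Sel(B)$ be the group of classes in $H^1(G_S,\rho\otimes_TB)$ that are trivial at each $\ell_i$ and lie in $H^1_f(\Q_p,\rho)\otimes_T B$ at $p$. With $D=T\otimes\Q_p/\Z_p$, we have $\Sel(D)=\Sel_{p^\infty}(J)_\m$. If $g\colon T\to O$ is a newform, then $H^1_f(\Q_p,\rho)\otimes_TO$ is a rank one direct summand of $H^1(\Q_p,\rho_g)$ contained in $H^1_f(\Q_p,\rho_g)$, and so equals it. Hence $\Sel(K/O)=\Sel(W_g)$.

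\begin{proposition}\label{prop:matrix}
There is a matrix $A\in M_3(T)$ such that, for every $B$ as above,
\[\Sel(B)\simeq\big\{a\in B^3:\ (a_i,(Aa)_i)\in\{(t_ib,s_ib):b\in B\}\text{ for }i=1,2,3\big\}.\]
The off-diagonal entries of $A$ are units. Modulo $\m$, the matrix $A$ becomes alternating after its rows are multiplied by suitable non-zero scalars.
\end{proposition}

\begin{proof}
Put $\ell=\ell_i$ and $\nu=1+\tau+\dots+\tau^{\ell-1}$, which acts invertibly on $\rho$. The cohomology of $\rho$ at $\ell$ is computed by the complex $\rho\to\rho^2\to\rho$ with differentials
\[m\mapsto\big((\tau-1)m,(\varphi-1)m\big),\qquad(m,m')\mapsto(\nu^{-1}\varphi-1)m-(\tau-1)m'.\]
In the basis of Proposition~\ref{prop:hecke}(1), it has the subcomplex
\[Te_2\to\{(xe_1,ye_2):x,y\in T\}\to Te_1.\]
The quotient is acyclic, since $\ell/u_i-1$ and $u_i/\ell-1$ are units. So the cohomology is computed by a complex
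\[C_i\colon\quad T\xrightarrow{(t_i,\,s_i)}T^2\longrightarrow T\]
in degrees $0,1,2$, whose differentials vanish modulo $\m$. In $H^1(\Q_\ell,V)=\F_p^2$, the unramified line is $x=0$ and the toric line is $y=0$.

Let $C$ be the mapping fibre of
\[R\Gamma(G_S,\rho)\to\big(H^1(\Q_p,\rho)/H^1_f(\Q_p,\rho)\big)[-1].\]
It is perfect by Lemma~\ref{lem:atp}, and
\[\Sel(B)=\ker\Big(H^1(C\otimes^{\mathbf L} B)\to\bigoplus_iH^1(C_i\otimes B)\Big).\]
The cohomology of $C\otimes^{\mathbf L}\F_p$ lies in degrees $1$ and $2$, and its Euler characteristic is zero by the global Euler characteristic formula. Its $H^1$ is $\Sel^\Sigma(V)$, so both groups have dimension three by Lemma~\ref{lem:GW}. We may therefore take $C$ to be a complex $T^3\to T^3$ in degrees $1,2$, and represent localization by a map of complexes $\lambda\colon C\to\bigoplus_iC_i$.

The maps
\[H^2(C\otimes\F_p)\to H^2(G_S,V)\to\bigoplus_iH^2(\Q_{\ell_i},V)\]
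are surjective, the second by Poitou--Tate duality and $H^0(\Q,V)=0$. Hence $\lambda$ is an isomorphism in degree two. In degree one, the three $x$-coordinates of $\lambda$ give an automorphism of $T^3$, because $\Sel^\emptyset(V)=0$. After a change of basis, $\lambda$ is thus given in degree one by $a\mapsto(a_i,(Aa)_i)_i$, for some matrix $A$. If $a\in B^3$ and $\lambda(a)$ is a coboundary, then $a$ is automatically a cocycle, since $\lambda$ is an isomorphism in degree two. This proves the formula for $\Sel(B)$.

Modulo $\m$, the $j$-th basis vector is a non-zero multiple of $c_{\ell_j}$, and $A_{ij}$ is its $y$-coordinate at $\ell_i$. This vanishes for $i=j$ by Lemma~\ref{lem:GW}. It is non-zero for $i\ne j$, because the primes are linked. The Tate pairing at $\ell_i$ has the form $\gamma_i(xy'+x'y)$ with $\gamma_i\in\F_p^\times$, so \eqref{eq:recip} gives $\gamma_iA_{ij}+\gamma_jA_{ji}\equiv0\pmod\m$.
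\end{proof}

For $c\subset\{1,2,3\}$, let $A_c$ be the corresponding principal submatrix of $A$. We say that a newform $g\colon T\to O$ has \emph{type} $c$ if it kills $I_c$. Each newform has exactly one type, by Proposition~\ref{prop:hecke}(1).

\begin{lemma}\label{lem:minors}
If $g$ has type $c$, then $\Sel(W_g)$ is zero when $\#c$ is even, and is isomorphic to $K/O$ when $\#c$ is odd. For $\#c$ odd, we have $\det A_c\in I_cT$.
\end{lemma}

\begin{proof}
Take $B=K/O$ in Proposition~\ref{prop:matrix}. The condition at $i$ becomes $a_i=0$ if $i\notin c$, and $(Aa)_i=0$ if $i\in c$. So $\Sel(W_g)$ is the kernel of $g(A_c)$ on $(K/O)^c$. Modulo $\m$, the matrix $A_c$ is invertible if $\#c$ is even, and has corank one if $\#c$ is odd. This settles the even case.

In the odd case, $\Sel(W_g)$ is either $K/O$ or a non-zero finite cyclic $O$-module. The determinant is a perfect alternating pairing $\rho_g\times\rho_g\to O(1)$. Flach's generalization of the Cassels--Tate pairing \cite{Flach} therefore gives a non-degenerate, $O$-balanced, skew-symmetric pairing on $\Sel(W_g)$ modulo its divisible subgroup. As $p$ is odd, this quotient is a direct sum of two isomorphic $O$-modules. This excludes the finite case, and so $g(\det A_c)=0$. The last assertion follows, since $T/I_cT$ is $\Z_p$-flat and $T[1/p]$ is a product of fields.
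\end{proof}

\begin{lemma}\label{lem:presentation}
The $T$-module $X$ has generators $b_1,b_2,b_3$ and defining relations
\begin{equation}\label{eq:relations}
s_ib_i=0,\qquad t_i\sum_jA_{ij}b_j=0\qquad(i=1,2,3).
\end{equation}
\end{lemma}

\begin{proof}
Suppose that $\alpha t_i+\beta s_i=0$ in $T$. By Proposition~\ref{prop:hecke}(1), $\alpha$ vanishes at every point where $s_i$ does, and $\beta$ vanishes at every point where $t_i$ does. As $T/s_iT$ and $T/t_iT$ are flat, we get $\alpha\in s_iT$ and $\beta\in t_iT$. So the sequence
\[T^2\xrightarrow{\diag(s_i,t_i)}T^2\xrightarrow{(t_i,\,s_i)}T\]
is exact. Since $T$ is Gorenstein, $D$ is isomorphic to the Pontryagin dual of $T$. Dualizing, we find that $\{(t_id,s_id):d\in D\}=D[s_i]\oplus D[t_i]$. Proposition~\ref{prop:matrix} now identifies $\Sel(D)$ with the set of $a\in D^3$ such that $s_ia_i=t_i(Aa)_i=0$ for all $i$. This is the dual of the stated module.
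\end{proof}

\subsection{Lifting the presentation}

Write $I_i$ and $R_i$ for $I_{\{i\}}$ and $R_{\{i\}}$, and put $R_{123}=R/(s)=\Z_p[[t_1,t_2,t_3]]$. We claim that $A$ lifts to a matrix over $R$, again called $A$, such that
\begin{equation}\label{eq:lift}
A_{ii}\in I_i\quad(i=1,2,3),\qquad\det A\in(s).
\end{equation}
By Lemma~\ref{lem:minors}, we can choose a lift satisfying the first three conditions. Its diagonal entries are non-units and its other entries are units, so all its $2\times2$ minors are units. By the same lemma, $\det A\in(s)+(h_1,h_2,h_3)$. We can then meet the last condition by adding an element of $(h_1,h_2,h_3)$ to $A_{12}$.

Let $\widetilde X$ be the $R$-module with generators $b_1,b_2,b_3$ and relations \eqref{eq:relations}. Thus $X=\widetilde X/(h_1,h_2,h_3)\widetilde X$.

\begin{proposition}\label{prop:resolution}
There is an exact sequence of $R$-modules
\[0\to\widetilde X\to R_1\oplus R_2\oplus R_3\oplus R_{123}\to\Z_p\to0,\]
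where all $s_i$ and $t_i$ act on $\Z_p$ by zero.
\end{proposition}

\begin{proof}
Let $v\in R_{123}^3$ be the cross product of the first two rows of $A$. Its entries are units, and $Av=0$ by \eqref{eq:lift}. Define $\widetilde X\to R_{123}$ by $b_j\mapsto v_j$, and define $\widetilde X\to R_i$ by $b_j\mapsto\delta_{ij}$. These maps respect \eqref{eq:relations}, by \eqref{eq:lift}. The cokernel of their sum is $R_{123}/(I_1+I_2+I_3)R_{123}=\Z_p$.

It remains to prove injectivity. Let $Y\subset\widetilde X$ be generated by the elements $t_ib_j$ with $i\neq j$. Since $s_ib_i=0$, we have $I_ib_i\subset Y$. So any element with zero image in $R_1\oplus R_2\oplus R_3$ lies in $Y$, and it is enough to show that $Y\to R_{123}$ is injective.

For $\{i,j,l\}=\{1,2,3\}$, the relations give
\begin{equation}\label{eq:Y}
A_{ij}t_ib_j+A_{il}t_ib_l=-t_iA_{ii}b_i\in t_iY.
\end{equation}
The element $t_ib_j$ is killed by $s_i$ and by $s_j$. Multiplying \eqref{eq:Y} by $s_l$, we also get $s_lt_ib_j\in t_i(s)Y$. By Nakayama's lemma, $(s)Y=0$, so $Y$ is an $R_{123}$-module. For each $i$, choose $j\neq i$ and put $z_i=v_j^{-1}t_ib_j$. By \eqref{eq:Y} and Nakayama's lemma, $z_1,z_2,z_3$ generate $Y$. Their images in $R_{123}$ are $t_1,t_2,t_3$.

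Fix $i\ne i'$. The vector $w=(t_it_{i'}b_j)_j\in Y^3$ is killed by rows $i$ and $i'$ of $A$. These two rows have unit minors, and $v$ spans their kernel. Hence $w_j=v_jz$ for some $z\in Y$ and all $j$. It follows that $t_{i'}z_i=z=t_iz_{i'}$. Thus the $z_i$ satisfy the Koszul relations. These generate all relations among $t_1,t_2,t_3$ in $R_{123}$, so $Y\to R_{123}$ is injective.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
Take Koszul homology of the sequence in Proposition~\ref{prop:resolution} with respect to $h=(h_1,h_2,h_3)$. By Proposition~\ref{prop:hecke}(3), the middle term has no higher homology. We obtain an exact sequence
\[0\to H_1(h;\Z_p)\to X\to\bigoplus_{\#c\text{ odd}}T/I_cT,\]
whose last term is torsion-free. The element $h_i$ acts on $\Z_p$ by $-\sigma_i$, and $(\sigma_1,\sigma_2,\sigma_3)$ is equivalent to $(p^k,0,0)$ under $\GL_3(\Z_p)$. So $H_1(h;\Z_p)\simeq(\Z/p^k\Z)^2$, and this is the torsion subgroup of $X$.
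\end{proof}

\section{Prescribed subgroups of $\Sha(J_0(N))$}\label{sec:groups}

We first check that every prime $p\ge5$ belongs to a good pair.

\begin{lemma}\label{lem:examples}
The newform of level $14$ forms a good pair with every prime $p\ge5$ other than $7$. The newform of level $11$ forms a good pair with $p=7$.
\end{lemma}

\begin{proof}
Each form is the only newform of its level. The elliptic curves $X_0(14)$ and $X_0(11)$ have discriminants $-2^67^3$ and $-11^5$, and neither has a $p$-isogeny for the primes in question. So $V$ is irreducible, and inertia at each bad prime acts through a non-trivial transvection. Hence the image is $\GL_2(\F_p)$. The congruence conditions in Definition~\ref{def:good}(2) are immediate. The curve $X_0(14)$ has a rational point of order $6$. If $a_p\equiv1\pmod p$, then $6p$ would divide its number of points over $\F_p$, contradicting the Hasse bound. For $X_0(11)$ we have $a_7=-2$. Finally, both curves have rank zero and no $p$-torsion in their Tate--Shafarevich groups for these $p$ \cite{GJPST}.
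\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
Write $G=\prod_{a}\Z/p_a^{k_a}\Z$, where the primes $p_a\ge5$ need not be distinct. Let $(f_a,p_a)$ be the good pair of Lemma~\ref{lem:examples}, and let $M_a\in\{11,14\}$ be its level. We choose disjoint sets $\Sigma_a$ of three primes larger than $11$, such that the primes $\ell\in\Sigma_a$:
\begin{itemize}
\item are admissible and pairwise linked for $(f_a,p_a)$;
\item satisfy $p_a^{k_a}\mid\ell+1-a_\ell(f_a)$;
\item are congruent to $1$ modulo every $p_b\neq p_a$.
\end{itemize}
This can be done one prime at a time, in infinitely many ways, by Lemma~\ref{lem:image} and the Chebotarev density theorem. The third condition is compatible with the others, because the maximal abelian subfield of the field in Lemma~\ref{lem:image} is $\Q(\mu_{p^k})$.

Put $N_a=M_a\prod_{\ell\in\Sigma_a}\ell$, and let $N$ be the least common multiple of the $N_a$. Let $Z_a\subset\Shb(J_0(N_a))$ be the group in Theorem~\ref{thm:three}, which contains $\Z/p_a^{k_a}\Z$. Let $\iota_a$ and $\pi_a$ be pullback and pushforward along the forgetful map $X_0(N)\to X_0(N_a)$. Then $\pi_a\iota_a$ is multiplication by $\prod_{q\mid N/N_a}(q+1)$. This integer is prime to $p_a$, by the choice of the $\Sigma_b$, and because $q+1$ divides $24$ for $q=2,7,11$.

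Suppose that $a\ne b$ and $p_a=p_b=p$, and put $M=M_a=M_b$. The curve $X_0(N_aN_b/M)$ is the normalization of the fibre product of $X_0(N_a)$ and $X_0(N_b)$ over $X_0(M)$. So $\pi_b\iota_a$ factors through the pushforward $J_0(N_a)\to J_0(M)$. As $\Sha(J_0(M))[p]=0$, this map kills $Z_a$. It follows that $\sum_a\iota_a\colon\bigoplus_aZ_a\to\Shb(J_0(N))$ is injective.
\end{proof}

\section{Almost all levels}\label{sec:density}

To prove Theorem~\ref{thm:density}, we show that a typical integer $N$ has a divisor to which Theorem~\ref{thm:three} applies, and that the resulting classes survive at level $N$. We will need three lemmas.

\begin{lemma}\label{lem:level}
In the setting of Theorem~\ref{thm:three}, let $N'$ be a multiple of $N$ that is prime to $p$. Suppose that no prime $q\nmid M$ dividing $N'$ satisfies both $q\equiv-1$ and $a_q\equiv0\pmod p$. Then $\Shb(J_0(N'))$ contains $(\Z/p\Z)^2$.
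\end{lemma}

\begin{proof}
We pass from $N$ to $N'$ by multiplying the level by one prime $q$ at a time. Let $\alpha,\beta\colon X_0(nq)\to X_0(n)$ be the degeneracy maps. If $q\mid n$, then $\alpha_*\alpha^*=q$. If $q\nmid n$, then $\alpha_*\alpha^*=q+1$ and $\beta_*\alpha^*=T_q$, and one of $q+1$ and $a_q$ is prime to $p$. In this case $T_q$ commutes with the maps used at the earlier steps. We obtain maps $J_0(N)\to J_0(N')\to J_0(N)$ whose composite lies in $\TT\smallsetminus\m$. The first map is therefore injective on $\Shb(J_0(N))[p^\infty]_\m$.
\end{proof}

\begin{lemma}\label{lem:manygood}
Let $M\ge17$ be prime. There are a newform $f$ of level $M$ and a number field $F$ with the following property. For every sufficiently large prime $p$ that splits completely in $F$, the pair $(f,p)$ is good for some embedding of the coefficient field of $f$ into $\Q_p$.
\end{lemma}

\begin{proof}
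Some newform $f$ of level $M$ has $L(f,1)\ne0$. Otherwise, Abel's theorem would make the divisor $(0)-(\infty)$ principal, whereas $X_0(M)$ has positive genus. By Kolyvagin--Logachev \cite{KL}, the associated abelian variety $A_f$ has finite Mordell--Weil and Tate--Shafarevich groups. Let $E$ be the coefficient field, and let $F=E(A_f[2])$.

Let $p$ be large and split completely in $F$. Conditions (1), (2), (4) and (5) of Definition~\ref{def:good} then hold for every embedding $E\to\Q_p$. Indeed, (1) follows from \cite{Ribet85}, since $f$ does not have complex multiplication. The ramification in (2) follows from level lowering \cite{Ribet90}, as there are no cusp forms of weight two and level one. Conditions (4) and (5) exclude only finitely many $p$.

Frobenius at $p$ is trivial on $A_f[2]$, so $a_p$ is divisible by a prime above $2$, and $a_p\neq1$. Every complex conjugate of $a_p-1$ has absolute value at most $2\sqrt p+1<p$. So some prime of $E$ above $p$ does not divide $a_p-1$, which gives (3).
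\end{proof}

The prime $p$ will grow with $N$, so we need a uniform form of the Chebotarev density theorem.

\begin{lemma}\label{lem:cheb}
Fix $M$. Let $(f,p)$ be a good pair of level $M$, and let $K$ be the field cut out by the homomorphism of Lemma~\ref{lem:image}, with $k=1$ and $j\le2$. Let $\mathcal C\subset\operatorname{Gal}(K/\Q)$ be a conjugation-stable subset of density $\delta>0$. As $p\to\infty$, the number of primes up to $x$ with Frobenius in $\mathcal C$ is $(1+o(1))\delta\operatorname{Li}(x)$, uniformly for
\[\log x\ge p^{30}\big(\log(2\ell_1\cdots\ell_j)\big)^2.\]
\end{lemma}

\begin{proof}
The degree $n$ of $K$ is at most $p^8$, and its discriminant $d$ satisfies $\log|d|\le n\log(nMp\ell_1\cdots\ell_j)$ \cite[Prop.\ 6]{SerreCheb}. By Lagarias--Odlyzko \cite[Thm.\ 1.3]{LO}, once $\log x\ge10n(\log|d|)^2$, the count differs from $\delta\operatorname{Li}(x)$ by at most
\[\delta\operatorname{Li}(x^\beta)+O\big(nx\exp(-c\sqrt{(\log x)/n})\big).\]
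Here $c>0$ is absolute, and $\beta$ is the possible exceptional zero of $\zeta_K$. The condition on $x$ holds in our range when $p$ is large. By Stark \cite[Thm.\ 3]{Stark}, $\beta$ is a zero of the zeta function of a quadratic subfield of $K$. The only such subfield is the one in $\Q(\mu_p)$, so $1-\beta\gg1/p$. Since $\delta\ge p^{-8}$ and $\log x\ge p^{30}$, both error terms are $o(\delta\operatorname{Li}(x))$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:density}]
We may assume that $\theta>1/2$. The integers with no prime factor in $[17,y]$ have density tending to zero as $y\to\infty$. It is therefore enough to fix a prime $M\ge17$, and to prove the conclusion for $N=Mn$, for all but $o(x)$ integers $n\le x$.

Put $L=\log\log(Mx)$. By Lemma~\ref{lem:manygood}, for large $x$ there is a good pair $(f,p)$ of level $M$ with $L^\theta<p\le2L^\theta$. Note that $L/p\to\infty$ and $L/p^2\to0$.

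Call a prime $q\nmid Mp$ \emph{bad} if $q\equiv-1$ and $a_q\equiv0\pmod p$. Its Frobenius is then conjugate to $\diag(-1,1)$, and this class has density $(p-1)^{-2}$ in $\GL_2(\F_p)$. We use the Brun--Titchmarsh inequality for $q\le\exp(p^{30})$, and Lemma~\ref{lem:cheb} with $j=0$ for larger $q$. This gives
\[\frac1p+\sum_{\substack{q\le x\\ q\text{ bad}}}\frac1q\ll\frac{\log p}p+\frac L{p^2}=o(1).\]
So all but $o(x)$ integers $n\le x$ are prime to $p$ and have no bad prime factor.

By Lemma~\ref{lem:level}, it remains to show that all but $o(x)$ integers $n\le x$ are divisible by three pairwise linked admissible primes. Define $y_1,\dots,y_6$ by $\log\log y_r=3^{r-7}L$, and consider the intervals $P_j=(y_{2j+1},y_{2j+2}]$ for $j=0,1,2$. Suppose that admissible primes $\ell_1\in P_0,\dots,\ell_j\in P_{j-1}$ have been chosen. The Frobenius elements described in Lemma~\ref{lem:image}, with $k=1$, have density
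\[\Big(1-\frac1p\Big)^j\frac{p-3}{(p-1)^2}\gg\frac1p.\]
For large $x$, Lemma~\ref{lem:cheb} applies throughout $P_j$, whatever the choice of $\ell_1,\dots,\ell_j$. Hence
\begin{equation}\label{eq:sum}
\sum_{\ell}\frac1\ell\gg\frac Lp,
\end{equation}
where $\ell$ runs over the admissible primes in $P_j$ that are linked to each of $\ell_1,\dots,\ell_j$.

Now choose $n\le x$ uniformly at random. Since $y_6=x^{o(1)}$, the fundamental lemma of Kubilius \cite[Ch.\ 3]{Elliott} applies: the joint distribution of the events $q\mid n$, for primes $q\le y_6$, is within $o(1)$ in total variation of that of independent events with probabilities $1/q$. In the independent model, we examine $P_0,P_1,P_2$ in turn. In each interval, we select the least admissible prime divisor that is linked to the primes already selected. Given the earlier steps, each step fails with probability at most $\exp(-cL/p)$ for some absolute $c>0$, by \eqref{eq:sum}. This tends to zero, so all three steps succeed with probability $1-o(1)$.
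\end{proof}

\end{document}
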